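\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\widetilde M}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title{Anosov diffeomorphisms and non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed non-positively curved manifold which supports a transitive Anosov diffeomorphism is flat. More generally, every transitive Anosov diffeomorphism of a closed aspherical manifold with CAT(0) fundamental group is topologically conjugate to an affine automorphism of a flat manifold. This answers the Anosov-Smale question for transitive diffeomorphisms of these manifolds, in every dimension and rank. The proof uses the Ruelle-Sullivan class as a calibration to show that the stable and unstable leaves are almost undistorted in the universal cover.
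\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold. A diffeomorphism $f$ of $M$ is {\em Anosov} when $TM$ is the direct sum of two $df$-invariant subbundles $E^s$ and $E^u$ and, for some Riemannian metric and some $\kappa\in(0,1)$,
\[
\|df(v)\|\leq\kappa\|v\| \ \text{ for } v\in E^s,\qquad \|df^{-1}(v)\|\leq\kappa\|v\| \ \text{ for } v\in E^u.
\]
The two bundles are tangent to the {\em stable} and {\em unstable} foliations. We say that $f$ is {\em transitive} if it has a dense orbit, and that it has {\em global product structure} if, in the universal cover, each stable leaf meets each unstable leaf exactly once.

The Anosov-Smale question~\cite{Smale} asks whether every Anosov diffeomorphism is topologically conjugate to an affine automorphism of an infranilmanifold. The classical results that we need, or that we extend, are the following:

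\begin{thm}\label{t:known}\
\begin{itemize}
\item[(a)] {\normalfont(Franks \cite{Fr}, Newhouse \cite{N}).} If $E^s$ or $E^u$ has rank one, then $f$ is topologically conjugate to an automorphism of a torus.
\item[(b)] {\normalfont(Ruelle-Sullivan \cite{RS}).} If $f$ is transitive and preserves orientations of $E^s$ and $E^u$, then the two foliations carry closed currents, which $f$ scales by $e^{\pm h_{top}(f)}$.
\item[(c)] {\normalfont(Brin-Manning \cite{BM}; see \cite[Section 2]{Ha}).} If $f$ has global product structure and $\pi_1(M)$ has polynomial growth, then $f$ is topologically conjugate to an affine automorphism of an infranilmanifold.
\item[(d)] {\normalfont(Yano \cite{Yano}).} No closed manifold of negative sectional curvature carries a transitive Anosov diffeomorphism.
\end{itemize}
\end{thm}

Yano's theorem and the linear examples on tori lie at the two ends of one class of manifolds, which leads to the following problem:

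\begin{que}\label{q}
Which closed manifolds of non-positive sectional curvature support transitive Anosov diffeomorphisms?
\end{que}

Much of the work towards this question has been about products:

\begin{thm}\label{t:products}\
\begin{itemize}
\item[(a)] {\normalfont(Gogolev-Lafont \cite{GL}, Neofytidis \cite{Neo2}).} There is no Anosov diffeomorphism on the product of an infranilmanifold with closed aspherical manifolds whose fundamental groups are non-trivial, have trivial center and have finite outer automorphism group.
\item[(b)] {\normalfont(Neofytidis \cite{Neo1}).} There is no transitive Anosov diffeomorphism with orientable $E^s$ and $E^u$ on the product of a negatively curved manifold and a rational homology sphere.
\item[(c)] {\normalfont(Zhang \cite{Zh}).} On a product of two hyperbolic surfaces, no transitive Anosov diffeomorphism with global product structure is homotopic to a product of pseudo-Anosov maps.
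\end{itemize}
\end{thm}

Geometric $4$-manifolds are studied in~\cite{Neo3}. These results depend on the positivity of the simplicial semi-norm or on a description of the automorphisms of $\pi_1(M)$. Neither is available for a general non-positively curved manifold, such as a manifold of rank one with large flats. Our first result needs no such information:

\begin{thm}\label{t:main1}
If a closed Riemannian manifold of non-positive sectional curvature supports a transitive Anosov diffeomorphism, then it is flat.
\end{thm}

Porteous~\cite{Po} determined the flat manifolds with Anosov diffeomorphisms, so Question \ref{q} has a complete answer:

\begin{cor}
A closed non-positively curved manifold supports a transitive Anosov diffeomorphism if and only if it is flat and every $\Q$-irreducible summand of multiplicity one in its holonomy representation is reducible over $\R$.
\end{cor}

The curvature condition enters only through the fundamental group. A group is {\em CAT(0)} if it acts geometrically (properly, cocompactly and isometrically) on a proper CAT(0) space.

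\begin{thm}\label{t:main2}
Let $M$ be a closed aspherical smooth manifold with CAT(0) fundamental group. If $f$ is a transitive Anosov diffeomorphism of $M$, then $\pi_1(M)$ is virtually abelian and $f$ is topologically conjugate to an affine automorphism of a flat manifold.
\end{thm}

Since products of CAT(0) groups are CAT(0), we obtain:

\begin{cor}\label{c:products}
Let $M_1,\dots,M_l$ be closed aspherical smooth manifolds with CAT(0) fundamental groups. If some $\pi_1(M_i)$ is not virtually abelian, then $M_1\times\cdots\times M_l$ does not support transitive Anosov diffeomorphisms.
\end{cor}

\begin{rem}
Anosov diffeomorphisms that preserve a volume are transitive, so the results apply to all of them. We do not know how to remove the transitivity assumption. We need it to make the Ruelle-Sullivan class positive on every unstable plane.
\end{rem}

\subsection*{Outline of the paper}
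In Section \ref{s:prelim} we choose a CAT(0) model for $\tM$ and represent the Ruelle-Sullivan class by a calibration. In Section \ref{s:growth} we show that almost every leaf has Euclidean volume growth in $\tM$. In Section \ref{s:cones} we deduce that typical leaves become flats in a suitable asymptotic cone, and that a point shared by many of these flats lies in the Euclidean factor. This leads in Section \ref{s:mono} to a monotonicity inequality which holds on {\em every} leaf. In Section \ref{s:proof} we bound the distortion of the leaves, prove Theorems \ref{t:main1} and \ref{t:main2}, and give examples.

Two steps adapt known ideas. Geodesic extension and density bounds for cycles of top rank, or of Morse type, are central in the work of Bestvina-Kleiner-Sageev~\cite{BKS}, Kleiner-Lang~\cite{KL} and Huang-Kleiner-Stadler~\cite{HKS}. In Section \ref{s:mono} the dynamics takes the place of their hypotheses. Proposition \ref{p:rect} is a variant of Hammerlindl's observation~\cite{Ha} that quasi-isometric foliations give global product structure.

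\section{The Euclidean factor and the Ruelle-Sullivan class}\label{s:prelim}

From now on $M$ and $f$ are as in Theorem \ref{t:main2}, and $\Gamma=\pi_1(M)$. By structural stability we may take $f$ smooth. By Theorem \ref{t:known} (a) we may assume that the ranks $s$ and $u$ of $E^s$ and $E^u$ are at least two. Transitivity is equivalent to the density of periodic points, so it passes to iterates and to finite covers. We may therefore assume, until the end of the proof, that $f$ preserves orientations of $E^s$ and $E^u$. We fix a lift to $\tM$, again called $f$, and define the automorphism $\phi$ of $\Gamma$ by $f\gamma=\phi(\gamma)f$.

Subsets of $M$ are identified with their preimages in $\tM$. The letters $c$ and $C$ denote positive constants which depend only on the data fixed in this section and may change from line to line. Each statement about unstable leaves has a stable counterpart, obtained by replacing $f$ with $f^{-1}$.

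\subsection{The Euclidean factor}

\begin{lem}\label{l:model}
There are a geometric product action of $\Gamma$ on a proper CAT(0) space $Y=\R^k\times X$, and equivariant Lipschitz maps $q\colon\tM\to Y$ and $p\colon Y\to\tM$ with $pq$ equivariantly Lipschitz homotopic to the identity, such that the following hold.
\begin{itemize}
\item[(a)] $\Gamma$ preserves no probability measure on $\partial X$.
\item[(b)] A subgroup $A\cong\Z^k$ acts on $\R^k$ as a lattice of translations and fixes a point of $X$. It is commensurable with $\phi(A)$.
\item[(c)] There are linear projections $\alpha,\beta$ of $\R^k$ which commute with the linear parts of $\Gamma$ and have $\ker\alpha\cap\ker\beta=0$. Regard them as maps on $Y$, and on $\tM$ through $q$, and put $d(x,y)=d_Y(qx,qy)$. Then, for $x,y\in\tM$ and $n\geq1$,
\begin{align*}
|\alpha(x)-\alpha(y)|&\leq Cn^C(1+d(f^nx,f^ny)),\\
|\beta(x)-\beta(y)|&\leq Cn^C(1+d(f^{-n}x,f^{-n}y)).
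\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
Restrict a geometric action to a minimal closed convex invariant subset $Y$, and split off the Euclidean de Rham factor: $Y=\R^k\times X$~\cite[II.6.15]{BH}. The action on $X$ is minimal and cocompact. It fixes no point of $\partial X$, because a unimodular group acting minimally and cocompactly fixes points at infinity only in the Euclidean factor~\cite[Theorem M]{CM1}.

(a) Suppose that $\nu$ is an invariant measure, and let $b$ be the $\nu$-average of the normalized Busemann functions. Then $b$ is convex and each $b\circ\gamma-b$ is constant. If these constants all vanish, then $b$ is constant by minimality. So some Busemann function is affine, and $X$ has a Euclidean factor by~\cite[Proposition 4.8]{CL}, a contradiction. Otherwise the sublevel sets of $b$ form an invariant nested family with empty intersection. Their boundaries meet in a non-empty set of intrinsic radius at most $\pi/2$~\cite[Theorem 1.1]{CL}, whose canonical center~\cite[Proposition 1.4]{BL} is fixed by $\Gamma$. This is again a contradiction.

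(b) The group $\Gamma$ commensurates a subgroup $A\cong\Z^k$ by~\cite[Theorem 2 (i)]{CM2}; in the Riemannian case this is due to Eberlein~\cite{Eb}. By the flat torus theorem, $A$ acts by translations on a $k$-flat $F$. The sphere $\partial F$ and its round measure are $\Gamma$-invariant. By (a), $\partial F=\partial\R^k$, and so $F=\R^k\times\{x_0\}$. The same applies to $\phi(A)$. Thus the orbits of $A$ and $\phi(A)$ are at finite Hausdorff distance, and the two groups are commensurable.

(c) Write the action on $\R^k$ as $v\mapsto\varrho(\gamma)v+\tau(\gamma)$. By (b), $\phi$ induces a linear automorphism $L$ of $A\otimes\R=\R^k$, and $\varrho(\phi(\gamma))=L\varrho(\gamma)L^{-1}$. Split $\R^k=E^-\oplus E^0\oplus E^+$ according to whether the eigenvalues of $L$ have modulus less than, equal to, or greater than one. Since $|L^n\varrho(\gamma)v|=|L^nv|$ for all $n\in\Z$, this splitting is $\varrho$-invariant. Let $\alpha$ and $\beta$ be the spectral projections with kernels $E^-$ and $E^+$.

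The operator $\tau'\mapsto L^{-1}\tau'\phi$ acts on the finite dimensional space $H^1(\Gamma;\varrho)$. Restriction to $A$ takes it to conjugation by $L$ on $\mathrm{End}(\R^k)$, and takes $\tau$ to the identity. Hence the component of $[\tau]$ in the generalized $1$-eigenspace $H$ also restricts to the identity. We replace $\tau$ by a cocycle representing this component. The new action is still geometric, because $A$ acts as before and each set $\{\gamma: d_X(\gamma x_0,x_0)\leq R\}$ is a finite union of cosets $A\gamma$.

Now $M$ and $Y/\Gamma$ are compact aspherical ANRs with fundamental group $\Gamma$. We obtain $q$ by geodesic coning over a triangulation, and $p$ and the homotopy by Lipschitz approximation. For each class in a basis of $H$ choose a smooth map $\tM\to\R^k$ which is equivariant for the corresponding affine action, and let $e$ be the tuple of these maps. They are unique up to bounded error. So $e\circ f=(J\otimes L)e+O(1)$ with $J$ unipotent, and the Euclidean coordinate of $q$ is a linear function of $e$ up to bounded error. On the image of $\beta$ the positive powers of $J\otimes L$ grow at most polynomially, and on the image of $\alpha$ the negative powers do. Iterating gives (c).
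\end{proof}

We scale the metric of $M$ so that $q$ is $1$-Lipschitz, and we write $B(x,r)=\{y\in\tM: d(x,y)\leq r\}$.

\subsection{Measures on leaves}

Let $W^u(x)$ be the unstable leaf of $x\in\tM$, let $d^u$ and $\vol$ be its Riemannian distance and volume, and let $B^u(x,r)$ be its balls. Put
\[
V(x,r)=\vol B^u(x,r).
\]
A {\em box} is a small open product neighborhood for the two foliations, with connected plaques of leaf diameter at most one. We fix boxes $U_1,\dots,U_l$ whose translates cover $\tM$.

The currents of Theorem \ref{t:known} (b) come from the Margulis measures $\mu^u$ and $\mu^s$ on unstable and stable leaves~\cite{RS}. The measures $\mu^u$ are invariant under stable holonomy, and $f$ multiplies them by $\lambda=e^{h_{top}(f)}$. Leaf balls of a given radius have $\mu^u$-measure bounded away from $0$ and $\infty$. In particular, each of $\mu^u(D)$ and $\vol(D)$ is at most $C$ times the other measure of the unit neighborhood of $D$ in the leaf. Applying $f^{-n}$ with $n$ of order $\log r$ shows that $V(x,r)\leq Cr^C$ for $r\geq1$.

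The local product $\mu=\mu^u\times\mu^s$ is a mixing $f$-invariant probability measure on $M$. All leaves are dense in $M$, and a measurable union of unstable leaves has measure $0$ or $1$~\cite{BoM}. The local product form gives the {\em mass transport} identity
\begin{equation}\label{e:mt}
\int_M\int_{W^u(x)}H(x,y)\,d\mu^u(y)\,d\mu(x)=\int_M\int_{W^u(x)}H(y,x)\,d\mu^u(y)\,d\mu(x)
\end{equation}
for every $\Gamma$-invariant Borel function $H\geq0$ on pairs of points in the same unstable leaf.

\subsection{The calibration}

Integration over stable leaves against the transverse measure $\mu^u$ is a closed current on $M$. Regularize it by averaging over diffeomorphisms $C^1$-close to the identity, as in~\cite{Su}. The displaced stable plaques remain positively transverse to $E^u$, and $\mu^u$ has full support. We therefore obtain a smooth closed $u$-form $\omega$ on $M$ with
\[
\omega|_{E^u}\geq c\cdot\vol \quad\text{and}\quad f^*[\omega]=\lambda[\omega].
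\]

We use the metric currents of Ambrosio-Kirchheim~\cite{AK}, always with compact support, and we write $\Ms$ for mass. A {\em closed cochain} on a complete CAT(0) space is a linear functional $\sigma$ on normal $u$-currents which vanishes on cycles and satisfies $|\sigma(T)|\leq\Ms(T)$. After scaling $\omega$,
\[
\Omega(T)=\int_{p_\#T}\omega
\]
is a closed cochain on $Y$. Then $r^{-u}\Omega$ is one on the rescaled space $Y/r=(Y,d_Y/r)$.

Let $g$ and $g'$ be $L$-Lipschitz maps from the support of $T$ to a complete CAT(0) space, at distance at most $\eps$ from each other. The geodesic homotopy applied to $\partial T$ gives, for every closed cochain $\sigma$ (see~\cite[Section 2]{We1}),
\begin{equation}\label{e:hom}
|\sigma(g_\#T)-\sigma(g'_\#T)|\leq C\eps L^{u-1}\Ms(\partial T).
\end{equation}

For a compactly supported Lipschitz function $\theta\geq0$ on an unstable leaf, let $[\theta]$ be the image under $q$ of the oriented leaf with multiplicity $\theta$. As $pq$ is homotopic to the identity with bounded tracks,
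\begin{equation}\label{e:cal}
\Omega[\theta]\geq c\int\theta-C\int|\nabla\theta|,\qquad \Ms[\theta]\leq C\int\theta,\qquad \Ms(\partial[\theta])\leq C\int|\nabla\theta|.
\end{equation}

\begin{lem}\label{l:lower}
For all $x$ and all $r\geq1$, both $V(x,r)$ and $\mu^u(B^u(x,r))$ are at least $cr^u$.
\end{lem}

\begin{proof}
Put $V=V(x,\cdot)$. For almost every $r$, the ball $D=B^u(x,r)$ is an integral current with $\Ms(\partial D)\leq V'(r)$. By the Euclidean isoperimetric inequality in CAT(0) spaces~\cite{We1}, the cycle $q_\#\partial D$ has a filling of mass at most $CV'(r)^{u/(u-1)}$. Thus
\[
cV\leq\Omega(q_\#D)+CV'\leq C(V')^{u/(u-1)}+CV'.
\]
For $r\geq1$ we have $V\geq c$, and so $(V^{1/u})'\geq c$.
\end{proof}

\section{Volume growth of leaves}\label{s:growth}

In this section we prove an upper bound which matches Lemma \ref{l:lower} on almost every leaf. It counts all the returns of the leaf to a ball of $\tM$.

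\subsection{Approximation through a simplex}

The first lemma is a partition of unity of the kind used for Lipschitz extension~\cite{JLS}. Let $\Delta$ be the simplex of probability vectors in $\R^n$, with the $\ell^1$-metric.

\begin{lem}\label{l:factor}
Let $z_1,\dots,z_n$ be points of a metric space $K$, and let $N\geq3$. Suppose that each point of $K$ is within $\eps$ of at least one $z_i$ and within $2\eps$ of at most $N$ of them. Then there is a $(C\log N/\eps)$-Lipschitz map $\psi\colon K\to\Delta$ with the following property. Let $z_i'$ be points of a complete CAT(0) space with $d(z_i',z_l')\leq d(z_i,z_l)+\eps$, and let $b(t)$ be the barycenter of $\sum t_i\delta_{z_i'}$ for $t\in\Delta$. Then $b\psi$ is $(C\log N)$-Lipschitz, and $d(b\psi(y),z_i')\leq4\eps$ whenever $d(y,z_i)\leq\eps$.
\end{lem}

\begin{proof}
Put $\varphi_i=(N^{2-d(z_i,\cdot)/\eps}-1)_+$ and $\psi_i=\varphi_i/\sum_l\varphi_l$. The denominator is at least $N-1$. If $d(y,y')\leq\eps/\log N$, then at most $2N$ of the $\varphi_i$ are non-zero at $y$ or $y'$, and each changes by at most $C(\varphi_i(y)+1)d(y,y')\log N/\eps$. This gives the bound for $\psi$, which is trivial for other pairs.

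Barycenters lie in the closed convex hull of the support and are $1$-Lipschitz for the $L^1$-Wasserstein distance~\cite{St}. The first fact gives the last assertion, and with it the Lipschitz bound for $b\psi$ when $d(y,y')\geq\eps$. When $d(y,y')\leq\eps$, the two measures are supported in a set of diameter at most $6\eps$, and the second fact applies.
\end{proof}

We extend $b$ to $\R^n$ by nearest point projection. The next lemma is a variant of Wenger's theorem on flat convergence~\cite{We2}.

\begin{lem}\label{l:semi}
Let $\sigma_j$ be closed cochains on complete CAT(0) spaces $Y_j$, and let $T_j$ be normal $u$-currents supported in compact sets $K_j\subset Y_j$, with $\Ms(T_j)+\Ms(\partial T_j)$ bounded. Suppose that the $K_j$ embed isometrically in one compact metric space, in which $K_j\to K$ and $T_j\to T$ weakly. If every $\eps$-separated subset of $K$ of diameter at most $10\eps$ has at most $N$ points, where $N\geq3$, then
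\[
\limsup_j|\sigma_j(T_j)|\leq C(\log N)^u\bigl(\Ms(T)+\eps\sup_j\Ms(\partial T_j)\bigr).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{l:factor}, with $2\eps$ for $\eps$, to a maximal $\eps$-separated subset of $K$ and to the union of $K$ with all $K_j$ for large $j$. Nearby points of $K_j$ define uniformly Lipschitz barycenter maps $b_j\colon\R^n\to Y_j$. By (\ref{e:hom}),
\[
|\sigma_j(T_j)-\sigma_j(b_{j\#}\psi_\#T_j)|\leq C\eps(\log N)^{u-1}\Ms(\partial T_j).
\]
The currents $\psi_\#T_j$ converge to $\psi_\#T$ weakly, hence in the flat norm of $\R^n$~\cite[4.2.17]{Fe}. So $\sigma_j(b_{j\#}\psi_\#(T_j-T))\to0$. Finally, $\Ms(b_{j\#}\psi_\#T)\leq C(\log N)^u\Ms(T)$.
\end{proof}

\subsection{Cubes of large calibrated volume}

Let $I=[-1,1]^u$.

\begin{lem}\label{l:cube}
There are $r_j\to\infty$ and $Cr_j$-Lipschitz maps $g_j\colon I\to Y$ with $|\Omega(g_{j\#}I)|\geq cr_j^u$.
\end{lem}

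\begin{proof}
The function $v(r)=\inf_xV(x,r)$ has polynomial growth. So there is $D$ such that, for each large integer $K$, there are arbitrarily large $r$ and points $x$ with $V(x,Kr)\leq K^Dv(r)$. For some integer $i\in[1,K-2]$ we then have
\[
V(x,(i+1)r)\leq(1+CK^{-1}\log K)\,V,\quad\text{where } V=V(x,ir).
\]
Let $\theta$ be the $(1/r)$-Lipschitz radial function which is $1$ on $B^u(x,ir)$ and $0$ outside $B^u(x,(i+1)r)$. A maximal $2r$-separated subset of $B^u(x,(K-1)r)$ has at most $K^D$ points. Apply Lemma \ref{l:factor} to its image under $q$, with $\eps=2r$ and $z_i'=z_i$. By (\ref{e:hom}) and (\ref{e:cal}),
\[
\Omega(b_\#\psi_\#[\theta])\geq\bigl(c-CK^{-1}(\log K)^u\bigr)V.
\]
Fix $K$ so that the right side is at least $cV/2$, and let $r\to\infty$.

The currents $P_r=r^uV^{-1}\psi_\#[\theta]$ have bounded mass and boundary mass, and along a subsequence they lie in a fixed simplex. The maps $b$ are $Cr$-Lipschitz, so the functionals $\sigma_r=r^{-u}\Omega\circ b_\#$ are uniformly continuous in the flat norm, and $\sigma_r(P_r)\geq c/2$. By compactness and polyhedral approximation~\cite[4.2.17, 4.1.23]{Fe}, a single real polyhedral chain $P$ satisfies $\sigma_r(P)\geq c/4$ along a subsequence. The restrictions of the maps $b$ to one simplex of $P$, parametrized by $I$, are the required maps.
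\end{proof}

Let $\Hm^u$ and $\Hm^u_\infty$ denote $u$-dimensional Hausdorff measure and content. The following lemma says that the volume growth of $f^n$ cannot come from covering a small set many times.

\begin{lem}\label{l:content}
For all $n\geq0$ we have $\max_i\Hm^u_\infty(qf^nU_i)\geq c\lambda^n$.
\end{lem}

\begin{proof}
Take $g_j$ from Lemma \ref{l:cube} and put $g_{j,n}=qf^npg_j$. Along a subsequence, the densities of the forms $r_j^{-u}(pg_j)^*\omega$ converge weak-$*$ to a non-zero $a\in L^\infty(I)$, and for each $n$ the pseudometrics $d_Y(g_{j,n}v,g_{j,n}w)/r_j$ converge uniformly to some $d_n$. By Kirchheim's differentiation theorem~\cite{Ki}, at almost every $v_0$ there are seminorms with
\[
d_n(v,w)=\|v-w\|_n+o(|v-v_0|+|w-v_0|).
\]
Choose such a $v_0$ which is a Lebesgue point of $a$ with $a(v_0)\neq0$. Restrict the $g_j$ to cubes that shrink slowly to $v_0$, and rescale the cubes and the $r_j$. We may thus assume that $a$ is a non-zero constant and that $d_n(v,w)=\|v-w\|_n$ for all $n$.

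Fix $n$. Since $f^*[\omega]=\lambda[\omega]$, we have $\Omega(g_{j,n\#}I)=\lambda^n\Omega(g_{j\#}I)+O(r_j^{u-1})$. Apply Lemma \ref{l:semi} in $Y/r_j$. The limit space is $(I,d_n)$, so $N$ depends only on $u$, and we may let $\eps\to0$. We obtain
\[
\Hm^u(I,d_n)\geq c\lambda^n.
\]
In particular $\|\cdot\|_n$ is a norm. Choose a $1$-Lipschitz linear map $\iota\colon(\R^u,\|\cdot\|_n)\to\ell^\infty_u$ with $u$-Lipschitz inverse. The functions
\[
y\mapsto\min_{v\in I}\bigl(\iota_i(v)+d_Y(y,g_{j,n}v)/r_j\bigr),\qquad i=1,\dots,u,
\]
define $(1/r_j)$-Lipschitz maps $Y\to\ell^\infty_u$ whose compositions with $g_{j,n}$ converge uniformly to $\iota$. By degree theory, these compositions cover $\iota(\frac12I)$ for large $j$. Therefore $\Hm^u_\infty(g_{j,n}I)\geq c\lambda^nr_j^u$. On the other hand, $pg_j(I)$ is covered by $Cr_j^u$ translates of the $U_i$, so $g_{j,n}I$ is covered by $Cr_j^u$ translates of the sets $qf^nU_i$.
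\end{proof}

\subsection{Euclidean growth}

\begin{prop}\label{p:growth}
There is $\Lambda$ such that, for $\mu$-almost every $x$,
\[
\Theta(x):=\limsup_{r\to\infty}\,r^{-u}\mu^u(W^u(x)\cap B(x,r))<\Lambda.
\]
\end{prop}

\begin{proof}
The function $\Theta$ is constant on unstable leaves, hence constant almost everywhere. We assume that $\Theta>\Lambda$ and bound $\Lambda$. For large $R$ there is $G\subset M$ with $\mu(G)>1-1/\Lambda$ such that each $y\in G$ has a radius $r_y\in[1,R]$ with
\begin{equation}\label{e:heavy}
\mu^u(B^u(y,R)\cap B(y,r_y))>\Lambda r_y^u.
\end{equation}
Fix $i$ and a large $n$. By (\ref{e:mt}), some $x\in U_i$ satisfies $\mu^u(B^u(x,2)\setminus f^{-n}G)\leq C/\Lambda$. Put $D=f^nB^u(x,1)$ and $D^+=f^nB^u(x,2)$. Then $f^nU_i$ lies within distance one of $D$, and $D^+$ contains the $(R+1)$-neighborhood of $D$ in its leaf.

The points of $D$ at leaf distance more than one from $G$ are covered by $C\mu^u(D^+\setminus G)\leq C\lambda^n/\Lambda$ unit balls. For the other points, apply the $5r$-covering lemma to the balls of $Y$ with center $qy$ and radius $r_y$, where $y\in G$ is within leaf distance one of $D$. By (\ref{e:heavy}), a disjoint family of these has $\sum r_y^u\leq\mu^u(D^+)/\Lambda$. Enlarging all radii by a fixed factor gives $\Hm^u_\infty(qf^nU_i)\leq C\lambda^n/\Lambda$. Lemma \ref{l:content} now bounds $\Lambda$.
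\end{proof}

\begin{cor}\label{c:once}
In $\tM$, a stable leaf and an unstable leaf meet at most once. Hence each leaf meets each box in at most one plaque, and is properly embedded.
\end{cor}

\begin{proof}
Otherwise, by transversality, there is a non-empty open set $O\subset M$ such that each $z\in O$ has a companion $z'\in W^s(z)\cap W^u(z)$ with $d^s(z,z')\leq C$ and $d^u(z,z')\geq c$. For almost every $x$ we have $f^{-n}x\in O$ for infinitely many $n>0$. The corresponding points $f^n((f^{-n}x)')$ converge to $x$ in $\tM$ and tend to infinity in $W^u(x)$. So $\mu^u(W^u(x)\cap B(x,2))=\infty$, contrary to Proposition \ref{p:growth}.
\end{proof}

\section{Asymptotic cones of leaves}\label{s:cones}

Fix a non-principal ultrafilter. From now on, limits and asymptotic statements in $j$ refer to it. When we use a compactness theorem, we pass to a subsequence which realizes the limits in question.

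Given scales $r_j\to\infty$, let $Y_\infty=\R^k\times X_\infty$ be the ultralimit of the spaces $Y/r_j$ with a fixed base point $o$. This is a complete CAT(0) space, on which $\Gamma$ acts isometrically and fixes $o$. The map $qfp$ induces a bi-Lipschitz homeomorphism $\Phi$ with $\Phi\gamma=\phi(\gamma)\Phi$. We write $\R^k$ for the Euclidean factor through $o$. It is $\Phi$-invariant by Lemma \ref{l:model} (b).

Bounded sequences $\bx=(x_j)$ in $\tM$ carry the Loeb measure $\hat\mu$~\cite{Lo}. It is invariant under $\Gamma$ and $f$, and it gives measure $\lim\mu(D_j)$ to the ultraproduct of uniformly bounded Borel sets $D_j$. We put
\[
Z^u(\bx)=\lim qW^u(x_j)\subset Y_\infty,\qquad Z^s(\bx)=\lim qW^s(x_j)\subset Y_\infty.
\]

\subsection{Typical leaves become flat}

\begin{lem}\label{l:regular}
For almost every $\bx$, all $t>0$ and all $y_j\in W^u(x_j)$ with $d(x_j,y_j)=O(r_j)$,
\begin{equation}\label{e:reg}
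\lim r_j^{-u}\mu^u(W^u(x_j)\cap B(y_j,tr_j))\leq\Lambda(2t)^u.
\end{equation}
\end{lem}

\begin{proof}
Let $G_j$ be the set of $y$ with $\mu^u(W^u(y)\cap B(y,r))\leq\Lambda r^u$ for all $r\geq\sqrt{r_j}$. By Proposition \ref{p:growth}, $\mu(G_j)\to1$. For each integer $K$, (\ref{e:mt}) gives
\[
\int_{G_j}\mu^u\bigl(W^u(x)\cap B(x,Kr_j)\setminus G_j\bigr)\,d\mu(x)\leq\Lambda(2Kr_j)^u\mu(M\setminus G_j).
\]
So for almost every $\bx$ the integrand at $x_j$ is $o(r_j^u)$, for all $K$. By Lemma \ref{l:lower}, $y_j$ is then within leaf distance $o(r_j)$ of $G_j$, and (\ref{e:reg}) follows.
\end{proof}

Assume (\ref{e:reg}). Together with Lemma \ref{l:lower} it shows, by counting disjoint balls, that
\begin{equation}\label{e:cover}
\text{each $t$-ball of $Z^u(\bx)$ is covered by at most $C$ limits of sets $qB^u(y_j,tr_j)$.}
\end{equation}
In particular $Z^u(\bx)$ is proper and doubling, and it is the pointed Gromov-Hausdorff limit of the rescaled sets $qW^u(x_j)$. The measures $r_j^{-u}q_*\mu^u$ converge to a measure $m$ on it, and every $t$-ball has $m$-measure between $ct^u$ and $Ct^u$. So $m$ is comparable to $\Hm^u$.

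\begin{lem}\label{l:rect}
If (\ref{e:reg}) holds, then at $m$-almost every point of $Z=Z^u(\bx)$ all Gromov-Hausdorff tangent spaces are $u$-dimensional normed spaces.
\end{lem}

\begin{proof}
Fix $R>1$. By slicing, there are $R_j\in[Rr_j,(R+1)r_j]$ such that the integral currents $S_j=q_\#(W^u(x_j)\cap B(x_j,R_j))$ have bounded mass and boundary mass in $Y/r_j$. Embed the uniformly compact sets $q(W^u(x_j)\cap B(x_j,R_j))$ in one compact space. By the compactness and closure theorems~\cite[Theorems 5.2 and 8.5]{AK}, the $S_j$ converge to an integral current $S$ in $Z$.

Let $z=\lim qy_j\in Z$ with $d(o,z)\leq R-1$, and let $t<1/4$. Let $\chi_j$ be a $(1/tr_j)$-Lipschitz function of $d(y_j,\cdot)$ which is $1$ on $B(y_j,tr_j)$ and $0$ outside $B(y_j,2tr_j)$. By (\ref{e:cal}) and Lemma \ref{l:lower}, $\lim r_j^{-u}\Omega[\chi_j]\geq ct^u$. Since $Z$ is doubling, Lemma \ref{l:semi} with $\eps\to0$ shows that $S$ has mass at least $ct^u$ in the $2t$-ball about $z$.

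Hence on the $(R-1)$-ball of $Z$ the mass measure of $S$ dominates a multiple of $\Hm^u$. This measure is concentrated on a countably $u$-rectifiable set, so $Z$ is countably $\Hm^u$-rectifiable. By~\cite[Lemma 4]{Ki}, for every $\eps>0$ almost all of $Z$ is covered by countably many $(1+\eps)$-bi-Lipschitz images of Borel subsets of $u$-dimensional normed spaces. The claim follows at the density points of these pieces, because the lower bound on the measure of balls makes a piece asymptotically dense near such a point.
\end{proof}

\begin{prop}\label{p:flat}
The scales $r_j$ can be chosen so that, for almost every $\bx$, the set $Z^u(\bx)$ is a $u$-flat and $Z^s(\bx)$ is an $s$-flat.
\end{prop}

\begin{proof}
Metrize the pointed Gromov-Hausdorff topology on proper spaces. Given $\eps>0$, let $E(r)\subset M$ be the set of $x$ for which $(qW^u(x),d_Y/r,qx)$ is more than $\eps$ away from every $u$-dimensional normed space. Start with arbitrary scales, and let $G_j$ be as in the proof of Lemma \ref{l:regular}. By Lemma \ref{l:lower} and (\ref{e:mt}),
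\[
c\,\mu(E(tr_j)\cap G_j)\leq\int_Mr_j^{-u}\mu^u\bigl(B^u(x,r_j)\cap E(tr_j)\cap G_j\bigr)\,d\mu(x).
\]
The integrand is at most $2^u\Lambda$. Its limit at $\bx$ is at most the $m$-measure of the set of points in the closed unit ball of $Z^u(\bx)$ at which $Z^u(\bx)/t$ is at least $\eps$ away from these normed spaces. By Lemma \ref{l:rect}, this tends to zero with $t$. By bounded convergence, $\lim_j\mu(E(tr_j))<\eps$ for all small $t$.

The same holds for stable leaves. So there are arbitrarily large $r$ at which both exceptional sets have measure less than $\eps$. Choose as the new $r_j$ such a scale for $\eps=1/j$. Then almost all the limits are normed spaces, and an isometrically embedded normed space in a CAT(0) space is a flat.
\end{proof}

We fix these scales. Call $\bx$ {\em typical} if every $f^n\bx$, $n\in\Z$, satisfies the conclusions of Lemma \ref{l:regular} and Proposition \ref{p:flat} for both foliations. Almost every $\bx$ is typical.

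\begin{lem}\label{l:hyp}
Let $\bx$ be typical and $n\geq0$. Then $\Phi^n$ multiplies distances by at most $C\kappa^n$ on $Z^s(\bx)$, and by at least $c\kappa^{-n}$ on $Z^u(\bx)$. Moreover $\alpha=0$ on $Z^s(\bx)$ and $\beta=0$ on $Z^u(\bx)$.
\end{lem}

\begin{proof}
By (\ref{e:cover}), a segment of length $t$ in $Z^s(\bx)$ is covered by at most $C$ closed sets whose images under $\Phi^n$ have diameter at most $2\kappa^nt$. The segment is connected, so its image has diameter at most $C\kappa^nt$. Apply the same argument to $\Phi^{-n}$ on $Z^u(f^n\bx)$. The last assertion follows from Lemma \ref{l:model} (c) on letting $n\to\infty$.
\end{proof}

\subsection{Points shared by many flats}

\begin{prop}\label{p:share}
If $\xi\in Z^s(\bx)$ for a set of $\bx$ of positive measure, then $\xi\in\R^k$.
\end{prop}

\begin{proof}
For any $\zeta\in Y_\infty$, the set $\{\bx:\zeta\in Z^s(\bx)\}$ is a countable intersection of ultraproducts of open unions of stable leaves. In particular it is measurable.

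Suppose that $\xi\notin\R^k$. Consider the flat simplices in $Y_\infty$ which have $o$ and $\xi$ as vertices and lie in $Z^s(\bx)$ for a set of $\bx$ of positive measure. Let $\Sigma$ be one of maximal dimension $e$. The convex set $\Sigma\cap\R^k$ has no interior in $\Sigma$, so it is $\Hm^e$-null.

For almost every $\bx$, all translates $\gamma\Sigma$ contained in the flat $Z^s(\bx)$ lie in a single $e$-plane. Otherwise there would be $\gamma$ and $\gamma'$ such that $\gamma\Sigma$ and a vertex of $\gamma'\Sigma$ span an $(e+1)$-simplex in $Z^s(\bx)$ for a set of positive measure. Translating by $\gamma^{-1}$ would contradict the maximality of $e$. All translates contain $o$, so their union in $Z^s(\bx)$ has uniformly bounded $\Hm^e$-measure. Its indicator function is therefore a bounded, measurable, $\Gamma$-equivariant function of $\bx$ with values in the separable Banach space $L^1(\Gamma\Sigma,\Hm^e)$. Let
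\[
v\colon\tM\longrightarrow L^1(\Gamma\Sigma,\Hm^e)
\]
be its conditional expectation with respect to the measure preserving map $\bx\mapsto\lim x_j$. Then $v$ is bounded, equivariant, non-negative and not almost everywhere zero. The conditional expectation of an ultraproduct of sets is the weak-$*$ limit of their indicator functions. By the first paragraph, each $v\circ f^{-n}$ is therefore almost everywhere constant along the stable plaques of every box.

Let $w_n(U)$ be the average of $v\circ f^{-n}$ over a box $U$. We claim that
\begin{equation}\label{e:osc}
\int_U\|v(f^{-n}x)-w_n(U)\|\,d\mu(x)\longrightarrow0.
\end{equation}
By the constancy along stable plaques, it suffices to compare the values at two independent random points of one unstable plaque. Their images under $f^{-n}$ are $\kappa^n$-close. Since $f$ preserves $\mu$, (\ref{e:osc}) follows by approximating $v$ in mean by a continuous equivariant map.

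Now $\tM$ is connected, so $U$ and $\gamma U$ are joined by a chain of overlapping boxes. By (\ref{e:osc}),
\[
\|\phi^{-n}(\gamma)w_n(U)-w_n(U)\|=\|w_n(\gamma U)-w_n(U)\|\longrightarrow0\qquad\text{for all }\gamma\in\Gamma.
\]
By mixing, $\|w_n(U)\|\to\int_M\|v\|\,d\mu>0$. Regard $w_n(U)$ as a finite measure on $Y_\infty\setminus\R^k$. Its images under $\Phi^n$ are then asymptotically $\Gamma$-invariant in total variation. There is a continuous equivariant map $Y_\infty\setminus\R^k\to\partial X$, which takes a sequence to the limit of its $X$-coordinates in $X\cup\partial X$. Pushing the measures to $\partial X$ and taking a weak limit contradicts Lemma \ref{l:model} (a).
\end{proof}

\section{A monotonicity inequality}\label{s:mono}

So far we only know about typical leaves. In this section we prove an estimate at every point of every leaf. The monotonicity formula for a calibrated cycle has an error term, given by its radial projection. This term is additive, so it is enough to control it on typical pieces of a fixed size.

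\subsection{Geodesics are tangent to the unstable flats}

Let $\bx$ be typical and put $F=Z^u(\bx)$. Let $z_j\in Y$ satisfy
\begin{equation}\label{e:slope}
|\beta(z_j)-\beta(x_j)|=o(d_Y(z_j,qx_j)).
\end{equation}
Let $\Psi^j_t\colon Y\to Y$ move each point a distance $tr_j$ along the geodesic to $z_j$, stopping at $z_j$. This is the gradient flow of a convex function, so it is $1$-Lipschitz; see~\cite[Section 4.1]{CL}. Let $\Psi_t$ be the limit map of $Y_\infty$.

\begin{lem}\label{l:extend}
For every $t>0$ we have $F\subset\Psi_t(F)$.
\end{lem}

\begin{proof}
Suppose that $\zeta\in F\setminus\Psi_t(F)$, and fix $R>d(o,\zeta)+t+1$. By (\ref{e:reg}) there are $R_j\in[Rr_j,(R+1)r_j]$ such that the set
\[
D_j=\{y\in W^u(x_j): d(x_j,y)<R_j\}
\]
is covered by $O(r_j^u)$ unit balls, and its frontier in the leaf by $O(r_j^{u-1})$ unit balls. Deform the inclusion of $\overline{D_j}$ first to $pq$, and then through the maps $p\Psi^j_{t'}q$ with $0\leq t'\leq t$. Let $S_j\subset\tM$ be the union of the final image and the track of the frontier. It is covered by $O(r_j^u)$ translates of the boxes $U_i$.

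The limit $S$ of the sets $qS_j$ is at positive distance from $\zeta$. Moreover $\beta=0$ on $S$, by Lemma \ref{l:hyp} and (\ref{e:slope}), because $\beta$ is affine along geodesics. For a small $\eps>0$, choose leaf balls $B_j\subset D_j$ of radius $\eps r_j$, with centers converging to $\zeta$, whose limit is disjoint from $S$.

By Corollary \ref{c:once}, a stable leaf through $B_j$ is a closed submanifold of $\tM$ which meets $\overline{D_j}$ transversely in one interior point. Intersection numbers mod $2$ are invariant under homotopies in which the frontier avoids the leaf. So this leaf meets $S_j$. Distinct points of $B_j$ lie on distinct stable leaves, and $\mu^u(B_j)\geq c(\eps r_j)^u$. By holonomy invariance and the pigeonhole principle, there are one box $U$, elements $\gamma_j\in\Gamma$ and $\eta>0$ such that $\gamma_jU$ meets $S_j$ and
\[
\mu\{y\in U:\gamma_jW^s(y)\cap B_j\neq\emptyset\}\geq\eta.
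\]

The sequence $(\gamma_j)$ defines an isometry $g$ of $Y_\infty$ with $go\in S$. Each $\Phi^ng\Phi^{-n}$ is an isometry too, defined by $(\phi^n(\gamma_j))$. For a set of typical $\by$ of positive measure, the flat $gZ^s(\by)$ contains a point $\xi(\by)\in F\setminus S$. Lemma \ref{l:hyp} gives $d(\Phi^n\xi(\by),\Phi^ngo)\to0$. As $\Phi^n$ expands $F$, all the points $\xi(\by)$ equal one point $\xi$.

By Proposition \ref{p:share}, $g^{-1}\xi\in\R^k$. Lemma \ref{l:hyp} gives $\alpha(g^{-1}\xi)=0$. Also $\beta(g^{-1}\xi)=0$, because $\beta(\xi)=0=\beta(go)$. Hence $\xi=go\in S$, a contradiction.
\end{proof}

For $z\in Y$ and $t>0$, let $\pi_{z,t}$ be the nearest point projection of $Y$ to the closed $t$-ball about $z$. It is $1$-Lipschitz, and it is $(t/t')$-Lipschitz outside the $t'$-ball when $t'\geq t$.

\begin{lem}\label{l:local}
There is $C_0$ with the following property. For each $\eps>0$ there are $\rho\geq10$, $\eta>0$ and an open set $G\subset M$ with $\mu(G)>1-\eps$ such that every $y\in G$ satisfies $V(y,3\rho)\leq C_0\rho^u$ and
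\begin{equation}\label{e:local}
|\Omega(\pi_{z,t\#}T)|\leq\eps\bigl(\Ms(T)+\rho\,\Ms(\partial T)\bigr)
\end{equation}
whenever $T$ is a normal $u$-current supported in $qB^u(y,\rho)$,
\[
d_Y(z,qy)\geq t+5\rho\quad\text{and}\quad|\beta(z)-\beta(y)|\leq\eta\,d_Y(z,qy).
\]
\end{lem}

\begin{proof}
Let $G_j$ be the interior of the set of points with these properties for $\rho=r_j$ and $\eta=1/j$. If the lemma fails, there is a typical $\bx$ with $x_j\notin G_j$. For $C_0$ large, the volume bound holds near $x_j$ by (\ref{e:reg}). So (\ref{e:local}) fails at points arbitrarily close to $x_j$.

We obtain projections $\pi_j=\pi_{z_j,t_j}$, where $z_j$ satisfies (\ref{e:slope}) and $d_Y(z_j,qx_j)\geq t_j+4r_j$. We also obtain currents $T_j$, supported in the unit neighborhood $K_j$ of $qB^u(x_j,2r_j)$, such that $\Ms(T_j)+\Ms(\partial T_j)=1$ in $Y/r_j$ and
\begin{equation}\label{e:fail}
r_j^{-u}|\Omega(\pi_{j\#}T_j)|>\eps.
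\end{equation}
Let $F_R$ be the closed $R$-ball of $F$ about $o$. The limit of the $K_j$ lies in $F_2$. The $\pi_j$ converge to a $1$-Lipschitz map $\pi$ from $Y_\infty$ to the ultralimit of the spaces $Y/r_j$ based at $\pi_j(qx_j)$.

Put $E_t=F\cap\Psi_t^{-1}(F)$. These sets increase as $t$ decreases, because $F$ is convex. By Lemma \ref{l:extend}, the $1$-Lipschitz image $\Psi_t(E_t\cap F_{2+t})$ contains $F_2$, so $\Hm^u(E_t\cap F_{2+t})\geq\Hm^u(F_2)$. Letting $t\to0$, we see that almost every $\xi\in F_2$ lies in $E_t$ for some $t\in(0,1)$. Then $[\xi,\Psi_t\xi]$ is a segment of length $t$ in $F$, and $\pi$ is constant on it. So the metric differential of $\pi|_{F_2}$ is degenerate almost everywhere, and $\Hm^u(\pi F_2)=0$ by the area formula~\cite{Ki}.

A normal $u$-current supported in an $\Hm^u$-null set is zero~\cite[Theorem 3.9]{AK}, so the currents $\pi_{j\#}T_j$ converge to zero. A $\delta$-separated subset of $\pi F_2$ has at most $C\delta^{-u}$ points. By Lemma \ref{l:semi}, the limit of the left side of (\ref{e:fail}) is at most $C\delta|\log\delta|^u$ for all small $\delta$. This is a contradiction.
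\end{proof}

\subsection{The estimate on every leaf}

\begin{prop}\label{p:mono}
There is $C$ such that, for each $\delta\in(0,1)$, all $r\geq r_0(\delta)$ and all $x\in\tM$,
\[
\vol\bigl(B^u(x,r)\cap B(x,\delta r)\bigr)\leq C\delta^u\,V(x,3r).
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{l:local} with $\eps=\delta^u$. Below, $r$ is large in terms of $\delta$, $\rho$, $\eta$ and $G$, while the constants do not depend on these. Put $W=W^u(x)$ and $V=V(x,3r)$.

\smallskip
{\em Step I: most of the ball lies in $G$.} The set $E=M\setminus G$ is closed, so for some $n$ its closed $\kappa^n$-neighborhood has measure less than $\eps$. A stable plaque of $U_i$ which meets $f^{-n}E$ is mapped by $f^n$ into this neighborhood. Hence $\mu^u(P\cap f^{-n}E)\leq C\eps\mu^u(P)$ for {\em every} unstable plaque $P$ of every $U_i$. Cover $f^{-n}B^u(x,2r+1)$ by translates of such plaques, which have bounded overlap, and apply $f^n$. For large $r$ we get
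\begin{equation}\label{e:equi}
\mu^u(B^u(x,2r+1)\setminus G)\leq C\eps V.
\end{equation}

Let $\{y_i\}$ be a maximal $(\rho/4)$-separated subset of $W\cap G$ for $d^u$. By Lemmas \ref{l:lower} and \ref{l:local}, the balls $B^u(y_i,\rho)$ have bounded overlap, and at most $CV/\rho^u$ of them meet $B^u(x,2r)$. Choose $(C/\rho)$-Lipschitz functions $\chi_i\geq0$ supported in these balls, with $\sum\chi_i\leq1$ and with equality on the unit neighborhood of $W\cap G$ in $W$.

\smallskip
{\em Step II: a recursion.} Put $\theta=(1-d^u(x,\cdot)/2r)_+$ and
\[
N_a(t)=\int_{B^u(x,2r)\cap B(x,t)}\theta^a\,d\vol,\qquad a=0,\dots,u+1.
\]
Let $a\geq1$ and $t\in[\delta r,4r]$. Choose $t'\in[2t,3t]$ so that the shell $\{|d(x,\cdot)-t'|\leq10\rho\}$ meets $B^u(x,2r)$ in volume at most $C\rho V/t\leq\eps V$. Put $\pi=\pi_{qx,t'}$. Using $(1/\rho)$-Lipschitz functions of $d(x,\cdot)$, write
\[
\theta^a=\theta_{\rm in}+\theta_{\rm shell}+\theta_{\rm out}
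\]
with non-negative terms. Here $\theta_{\rm in}$ is supported in $B(x,t')$ and equals $\theta^a$ on $B(x,t)$, the second term is supported in the shell, and $\theta_{\rm out}$ vanishes on $B(x,t'+6\rho)$.

The projection $\pi$ fixes $[\theta_{\rm in}]$. So (\ref{e:cal}) gives
\[
\Omega(\pi_\#[\theta_{\rm in}])\geq cN_a(t)-C\eps V\quad\text{and}\quad|\Omega(\pi_\#[\theta_{\rm shell}])|\leq C\eps V.
\]
If $\chi_i\theta_{\rm out}\neq0$, then $d(x,y_i)\geq t'+5\rho$ and $d^u(x,y_i)\leq3r$. Lemma \ref{l:model} (c), with $n$ of order $\log r$, gives
\[
|\beta(x)-\beta(y_i)|\leq C(\log r)^C\leq\eta\delta r\leq\eta\,d(x,y_i).
\]
Thus (\ref{e:local}) applies, and $|\Omega(\pi_\#[\chi_i\theta_{\rm out}])|\leq C\eps\rho^u$. The rest of $[\theta_{\rm out}]$ has mass at most $C\eps V$ by (\ref{e:equi}). Adding up,
\[
cN_a(t)\leq\Omega(\pi_\#[\theta^a])+C\eps V.
\]
The current $\pi_\#[\theta^a]$ lies in a ball of radius $3t$. By (\ref{e:hom}), applied to the identity and a constant map, $\Omega(\pi_\#[\theta^a])\leq Ct\,\Ms(\pi_\#\partial[\theta^a])$. We have $|\nabla\theta^a|\leq C\theta^{a-1}/r$, and $\pi$ is $C2^{-i}$-Lipschitz outside the ball of radius $2^it$. Hence
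\begin{equation}\label{e:rec}
N_a(t)\leq C\delta^uV+C\,\frac tr\sum_{i\geq0,\ 2^it\leq4r}2^{-i(u-1)}N_{a-1}(2^it).
\end{equation}

\smallskip
{\em Step III: iteration.} We have $N_0\leq V$. By induction and (\ref{e:rec}),
\[
N_a(t)\leq C(t/r)^{a-1/2}V\qquad\text{for }0\leq a\leq u\text{ and }t\in[\delta r,4r],
\]
since at each step the sum is bounded by a multiple of the bound for its first term. For $a=u+1$ the last term dominates instead, and the sum is at most $C(t/r)^{u-1}V$. So $N_{u+1}(\delta r)\leq C\delta^uV$. As $\theta\geq1/2$ on $B^u(x,r)$, this finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t:main1} and \ref{t:main2}}\label{s:proof}

In this section $\eps>0$ is small, and $C_\eps$ denotes constants which may depend on it.

\subsection{Distortion of leaves}

\begin{lem}\label{l:upper}
For all $x$ and all $r\geq1$ we have $V(x,r)\leq C_\eps r^{u+\eps}$.
\end{lem}

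\begin{proof}
Proposition \ref{p:mono} gives $V(y,\delta r)\leq C\delta^uV(y,3r)$. Iterating with a small $\delta$,
\begin{equation}\label{e:mon}
V(y,r)\leq C_\eps(r/R)^{u-\eps}V(y,R)\qquad\text{for }1\leq r\leq R.
\end{equation}
By Proposition \ref{p:growth}, there is $x_0$ with $V(x_0,R)\leq CR^u$ for all $R\geq1$. Since all leaves are dense, there is $R_0$ such that every unstable $R_0$-ball contains a whole plaque of some translate of each $U_i$.

Let $r$ be large. For some $n$ of order $\log r$, the set $f^{-n}B^u(x,r+1)$ lies in a plaque of a translate of some $U_i$. After a translation, stable holonomy in that box moves it into $B^u(f^{-n}x_0,R_0)$. Apply $f^n$. We obtain a set $D\subset B^u(x_0,R)$, with $R=r^C$, which has the same $\mu^u$-measure as $B^u(x,r+1)$. The holonomy now runs along stable paths of length at most $\kappa^n$, so $D$ has leaf diameter at most $Cr$. By (\ref{e:mon}) at a point of $D$, we get $V(x,r)\leq C\mu^u(D)\leq C_\eps r^uR^\eps$. It remains to rename $\eps$.
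\end{proof}

\begin{prop}\label{p:dist}
Let $\ell\geq1$. A path in a stable or unstable leaf with $d$-diameter at most $\ell$ has leaf diameter at most $C_\eps\ell^{1+\eps}$.
\end{prop}

\begin{proof}
Consider an unstable path of leaf diameter $L$. Let $\delta<1/4$, and let $r\leq L/2$ satisfy $r\geq r_0(2\delta)$ and $\delta r\geq\ell$. Given $x$ on the path, there are points of the path at leaf distance $3i\delta r$ from $x$, for all integers $0\leq i\leq1/4\delta$. The leaf balls of radius $\delta r$ about them are disjoint and lie in $B^u(x,r)\cap B(x,2\delta r)$. By Proposition \ref{p:mono}, one of these points $x'$ satisfies
\[
V(x',\delta r)\leq C\delta^{u+1}V(x,3r).
\]
Fix $\delta$ with $C\delta^{u+1}\leq(\delta/3)^{u+1-\eps}$. Unless $L\leq C_\eps\ell$, we can iterate from $3r=L$ until the radius is comparable to $\ell$. Lemmas \ref{l:lower} and \ref{l:upper} then give
\[
\ell^u\leq C_\eps(\ell/L)^{u+1-\eps}L^{u+\eps},
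\]
that is, $L^{1-2\eps}\leq C_\eps\ell^{1-\eps}$. It remains to rename $\eps$.
\end{proof}

A {\em rectangle} is a continuous map $Q\colon[0,1]^2\to\tM$ such that each slice $Q(\cdot,t)$ lies in an unstable leaf and each slice $Q(t,\cdot)$ lies in a stable leaf.

\begin{prop}\label{p:rect}
Let $\ell\geq1$. An unstable path and a stable path of lengths at most $\ell$, with the same initial point, are the sides $Q(\cdot,0)$ and $Q(0,\cdot)$ of a rectangle of $d$-diameter at most $C_\eps\ell^{1+\eps}$. Moreover, $f$ has global product structure.
\end{prop}

\begin{proof}
First let $Q$ be any rectangle with such sides, of $d$-diameter $D\geq2$. Choose the least $n$ with $\kappa^n\leq D^{-3\eps}$. Then $f^n$ is $CD^{C\eps}$-Lipschitz. By Proposition \ref{p:dist}, the stable slices of $Q$ have leaf diameter at most $C_\eps D^{1+\eps}$. So $f^nQ$ has $d$-diameter at most
\[
D'=C_\eps(D^{C\eps}\ell+D^{1-2\eps}).
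\]
By Proposition \ref{p:dist} again, the unstable slices of $f^nQ$, and hence those of $Q$, have leaf diameter at most $C_\eps(D')^{1+\eps}$. Thus $D\leq C_\eps(D^{C\eps}\ell^{1+\eps}+D^{1-\eps})$. This is the stated bound, after renaming $\eps$.

Now slide the unstable path along the stable path by holonomy. As long as this is possible, the moving path has bounded leaf diameter, by what we have just proved. By compactness, holonomy is defined on unstable balls of a given radius along all stable paths of some fixed small length. So the rectangle exists.

Consequently, the union of the stable leaves which meet a given unstable leaf is saturated by both foliations. Such a set is open and closed, so it is all of $\tM$. Together with Corollary \ref{c:once}, this is global product structure.
\end{proof}

\subsection{Proof of Theorem \ref{t:main2}}

Let $U$ be a box and let $\bx$ be a typical sequence in $U$. Let $\xi=\lim qx_j'$, where $x_j'\in B^s(x_j,r_j)$. We claim that $\xi\in Z^s(\by)$ for every sequence $\by$ in $U$.

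We may assume that $y_j$ lies in the unstable plaque of $x_j$. Join $x_j$ to $y_j$ and to $x_j'$ by leaf geodesics, and let $y_j'\in W^s(y_j)\cap W^u(x_j')$ be the fourth corner of the rectangle which they span. For $n$ a small multiple of $\log r_j$, the images of both geodesics under $f^n$ have length at most $r_j^{1-c}$. By Propositions \ref{p:rect} and \ref{p:dist}, with $\eps$ small,
\[
d^u(x_j',y_j')\leq d^u(f^nx_j',f^ny_j')\leq C_\eps r_j^{(1-c)(1+\eps)^2}=o(r_j).
\]
This proves the claim.

By Proposition \ref{p:share} and Lemma \ref{l:hyp}, the point $\xi$ lies in the subspace $\ker\alpha$ of $\R^k$. By Lemma \ref{l:lower}, these points $\xi$ form a set of positive $m$-measure, hence of positive $\Hm^s$-measure. So $\dim\ker\alpha\geq s$. In the same way $\dim\ker\beta\geq u$. The two kernels meet trivially, so
\[
k\geq s+u=\dim M.
\]
The manifold $\tM/A$ is homotopy equivalent to the $k$-torus and has dimension at most $k$, so it is closed. Thus $A$ has finite index in $\Gamma$.

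Neither this conclusion nor global product structure is affected by the finite cover and the iterate taken in Section \ref{s:prelim}. By Theorem \ref{t:known} (c), the original diffeomorphism is topologically conjugate to an affine automorphism of an infranilmanifold. That manifold has virtually abelian fundamental group, so it is flat. This completes the proof. \qed

\subsection{Proof of Theorem \ref{t:main1}}

A closed non-positively curved $n$-manifold $M$ is aspherical and has CAT(0) fundamental group. If it supports a transitive Anosov diffeomorphism, then $\pi_1(M)$ contains $\Z^n$ by Theorem \ref{t:main2}. By the flat torus theorem, $\tM$ contains an $n$-flat, which must be all of $\tM$. \qed

\subsection{Examples}

\begin{ex}[Rank one]
By Theorem \ref{t:main1}, a single negatively curved tangent plane in a closed non-positively curved manifold rules out transitive Anosov diffeomorphisms. This covers all rank one manifolds of dimension at least two. Their fundamental groups need not be hyperbolic: Schroeder's examples~\cite{Sc} contain flat tori of codimension two.
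\end{ex}

\begin{ex}[Large outer automorphism groups]
Corollary \ref{c:products} puts no condition on the automorphisms of the fundamental groups of the factors. It applies to every non-flat product of tori, hyperbolic surfaces, closed non-positively curved graph $3$-manifolds and closed locally symmetric spaces of non-compact type. In particular it contains the transitive case of the question of Gogolev and Lafont on products of surfaces~\cite[Section 7.2]{GL}.
\end{ex}

\begin{ex}[Singular metrics]
Davis, Januszkiewicz and Lafont~\cite{DJL} constructed closed smooth $4$-manifolds which carry locally CAT(0) metrics but no Riemannian metrics of non-positive curvature. By Theorem \ref{t:main2}, they support no transitive Anosov diffeomorphisms. The same holds for their products with closed non-positively curved manifolds, and for every closed smooth manifold homotopy equivalent to such a product.
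\end{ex}

\end{document}
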